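# The Jordan constant of the Cremona group of rank $n$ is $n^{\Theta(n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite group of birational automorphisms of a complex rationally connected variety of dimension $n$ has a normal abelian subgroup of index at most $(2n)^{1600n}$. Over $\mathbb Q$, such a group has order at most $(2n)^{830n}$. Both bounds are optimal up to the constant in the exponent. The proof does not use boundedness of Fano varieties.

## 1. Introduction

The *Jordan constant* $J(\Gamma)$ of a group $\Gamma$ is the least $J$ such that every finite subgroup of $\Gamma$ has a normal abelian subgroup of index at most $J$. Finite linear groups are controlled by two classical theorems. Jordan proved that $J(\mathrm{GL}_n(\mathbb C))$ is finite; it equals $(n+1)!$ for $n\ge 71$ [Co]. Minkowski bounded the orders of finite subgroups of $\mathrm{GL}_n(\mathbb Q)$ by $n^{O(n)}$. Serre [Se] proved analogues of both theorems for the plane Cremona group, and asked for analogues for $\mathrm{Cr}_n(k)=\mathrm{Bir}(\mathbb P^n_k)$ for all $n$.

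### Previous results

Prokhorov and Shramov [PS14, PS16] proved that both bounds exist in every dimension. Their proof relies on Birkar's theorem on boundedness of Fano varieties [Bi] and gives no explicit constants; see the survey [Mo, §8].

Explicit bounds for arbitrary finite subgroups were known only for $n\le 3$, where they rest on classification results.

* Yasinsky [Ya] showed that $J(\mathrm{Cr}_2(\mathbb C))=7200$.
* Prokhorov and Shramov [PS17] showed that $J(\mathrm{Cr}_3(\mathbb C))\le 10368^2$.
* Zaitsev [Za] showed that finite subgroups of $\mathrm{Cr}_3(\mathbb Q)$ have order less than $10^{17}$.

More is known for special classes of groups. In dimension three, Loginov completed the sharp bounds on the ranks of $p$-subgroups [Lo21] and the classification of abelian subgroups [Lo26]. In dimension $n$, Xu [Xu], using a fixed point theorem of Haution, showed that $p$-subgroups are abelian for $p>n+1$. Kollár and Zhuang [KZ] proved the sharp rank bound $pn/(p-1)$. Haution [Ha] obtained further explicit restrictions on $p$-subgroups for each fixed $p$. These results do not bound, for instance, the primes $p$ for which $\mathrm{PSL}_2(\mathbb F_p)\subset\mathrm{Cr}_4(\mathbb C)$ or $\mathbb Z/p\subset \mathrm{Cr}_4(\mathbb Q)$.

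### New results

**Theorem A.** *Let $X$ be a complex rationally connected variety of dimension $n\ge1$, and let $G\subset \mathrm{Bir}(X)$ be finite.*

1. *$G$ has an abelian subgroup of index at most $(2n)^{800n}$ which is generated by $n$ elements and has a fixed point on every projective $G$-equivariant model of $X$.*
2. *$G$ has a characteristic abelian subgroup of index at most $(2n)^{1600n}$.*

The group $\mathfrak A_5\wr \mathfrak S_n$ acts faithfully on $(\mathbb P^1)^n$ and has no nontrivial abelian normal subgroup. Hence
$$60^n\,n!\ \le\ J(\mathrm{Cr}_n(\mathbb C))\ \le\ (2n)^{1600n}.$$
Thus $\log J(\mathrm{Cr}_n(\mathbb C))$ has order of magnitude $n\log n$, as it does for $\mathrm{GL}_n(\mathbb C)$.

**Theorem B.** *Let $k$ be a field of characteristic $0$ such that $m=[k\cap\mathbb Q^{\rm ab}:\mathbb Q]$ is finite, for example a finitely generated field. Let $X$ be a geometrically rationally connected $k$-variety of dimension $n\ge1$. Every finite subgroup $G\subset\mathrm{Bir}(X)$ satisfies*
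$$|G|\le (2n)^{830n}\,m^{30n}.$$

The group $\mathrm{PGL}_2(\mathbb Q)\wr\mathfrak S_n\subset\mathrm{Cr}_n(\mathbb Q)$ has a subgroup of order $12^nn!$, and $\mathrm{Cr}_n(\mathbb Q(\zeta_e))$ contains $\mu_e^n$. So the dependence on each of $n$ and $m$ is optimal up to the constants in the exponents. We have not tried to optimize these constants. For $n\le3$ the bounds quoted above are numerically better.

### Method

Section 2 shows that every rationally connected variety is equivariantly birational to a tower of fibrations whose $d$-dimensional fibres have degree at most $(3nd)^d$. We do not require the fibres to be Fano, or even rationally connected. This freedom replaces boundedness of Fano varieties.

Section 3 shows that a nilpotent group acting on a projective variety has an abelian subgroup whose index is roughly at most the square of the degree. Section 4 controls abelian normal subgroups by counting their weights. Section 5 combines these bounds using the structure theory of finite groups.

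### Results used

Besides standard facts, such as Kawamata–Viehweg vanishing, we use the following.

**(F1)** Let $X$ be a geometrically uniruled variety over a field of characteristic $0$ and let $G\subset\mathrm{Bir}(X)$ be finite. Then $X$ is equivariantly birational to a $G$-Mori fibre space with terminal singularities [BCHM, Pr].

**(F2)** Through every smooth point of a normal $n$-dimensional Fano variety over an algebraically closed field there is a curve $C$ with $-K\cdot C\le 2n$ (Miyaoka–Mori; see [Ko, II.5.8]).

**(F3)** Let a $p$-group $P$ act faithfully on a complex rationally connected $n$-fold. If $p>n+1$, then $P$ is abelian [Xu]. If $P\cong(\mathbb Z/2)^r$, then $r\le 2n$ [KZ].

**(F4)** A finite group with an abelian subgroup of index $a$ has a characteristic abelian subgroup of index at most $a^2$ (Chermak–Delgado; see [Is, Theorem 1.41]).

**(F5)** Let $H$ be a finite solvable group, with Fitting subgroup $\mathbf F(H)$ and Frattini subgroup $\Phi(H)$. Then $\mathbf F(H)/\Phi(H)$ is a faithful semisimple $H/\mathbf F(H)$-module (Gaschütz). Consequently $|H/\mathbf F(H)|\le|\mathbf F(H)|^{9/4}$ (Pálfy–Wolf). See [MW, Theorems 1.12 and 3.5].

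**(F6)** The classification of finite simple groups, and two of its consequences. A finite simple group $S$ is generated by two elements, so $|\mathrm{Aut}\,S|\le|S|^2$. If $S$ is nonabelian and not isomorphic to any $\mathrm{PSL}_2(\mathbb F_q)$, then every abelian subgroup of $S$ has order less than $|S|^{1/3}$ [Vd].

## 2. Towers with fibres of small degree

A *polarization* of a field extension $K/E$ is a graded domain $R=\bigoplus_{t\ge0}R_t$ with $R_0=E$, generated by a nonzero finite-dimensional $E$-space $R_1$, together with an identification of $K$ with the function field of $\operatorname{Proj}R$. We write $\deg R$ for the degree of this projective $E$-variety. Groups act on $R$ by graded ring automorphisms, and **may act nontrivially on $E$**.

**Theorem 2.1.** *Let $X$ be a geometrically rationally connected variety of dimension $n$ over a field $k$ of characteristic $0$, and let $G\subset\mathrm{Bir}(X)$ be finite. There are $G$-stable fields*
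$$k=K_0\subset K_1\subset\dots\subset K_r=k(X),\qquad d_i=\operatorname{trdeg}(K_i/K_{i-1})\ge1,$$
*and $G$-equivariant polarizations $R^{(i)}$ of $K_i/K_{i-1}$ such that*
$$\dim_{K_{i-1}}R^{(i)}_t\le\binom{3nd_it+d_i}{d_i}\qquad\text{for all }t\ge0 .$$
*An element of $G$ acts trivially on $R^{(i)}$ if and only if it acts trivially on $K_i$.*

In particular $\sum d_i=n$, and
$$\dim R^{(i)}_t\le(11nt)^{d_i}\quad(t\ge1),\qquad \deg R^{(i)}\le(3nd_i)^{d_i}\le(2n)^{2d_i}.\tag{1}$$

The theorem will follow by iterating the next proposition.

**Proposition 2.2.** *Let $X$ be a geometrically integral klt Fano variety of dimension $n\geq1$ over a field $E$ of characteristic $0$, and put $K=E(X)$. There are a field $E\subset K'\subset K$ with $d=\operatorname{trdeg}(K/K')\ge1$ and a polarization $R$ of $K/K'$ such that*
$$\dim_{K'}R_t\le\binom{3ndt+d}{d}.$$
*Every automorphism of the scheme $X$, not necessarily $E$-linear, preserves $K'$ and acts naturally on $R$.*

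The proof combines three known techniques: Demailly's Seshadri criterion for adjoint systems; quotients by chains of curves, due to Campana and Kollár–Miyaoka–Mori (see [Ko, IV.4]); and differentiation along a parameter space, due to Ein–Küchle–Lazarsfeld [EKL]. For related uses of the last technique see [HK, AI]. The essential choice here is to rescale $-K_X$ by its Seshadri constant.

*Proof.* Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $E$. Call a point of $X(\Omega)$ *generic* if it lies over the generic point of $X$. Such points are smooth, and $\mathrm{Aut}(\Omega/E)$ permutes them transitively. For points $x,y,\dots$, let $E\langle x,y,\dots\rangle$ be the algebraic closure in $\Omega$ of the field they generate over $E$.

**Step 1. A birational system with small Seshadri constant.** Put $L=-K_X$. The Seshadri constant
$$\varepsilon=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC}$$
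is the same at all generic points $x$, and $0<\varepsilon\le2n$ by (F2). Put $\ell=\lfloor 2n/\varepsilon\rfloor\ge1$ and $M=\ell L$.

Let $x\ne y$ be generic points. Let $\beta\colon\tilde X\to X_\Omega$ be their blow-up, with exceptional divisors $\Delta_x,\Delta_y$. Then
$$(\beta^*M-\Delta_x-\Delta_y)-K_{\tilde X}=\tfrac n\varepsilon(\beta^*L-\varepsilon\Delta_x)+\tfrac n\varepsilon(\beta^*L-\varepsilon\Delta_y)+\bigl(\ell+1-\tfrac{2n}\varepsilon\bigr)\beta^*L$$
is nef and big. Kawamata–Viehweg vanishing for $\mathbb Q$-Cartier Weil divisors gives $H^1(\tilde X,\beta^*M-\Delta_x-\Delta_y)=0$. So $|M|$ separates $x$ and $y$.

It follows that the ratios of elements of $H^0(X,M)$ generate $K$ over $E$. Otherwise two distinct $E$-embeddings $K\to\Omega$ would agree on all these ratios.

Call an integral curve $C\subset X_\Omega$ *short at* a generic point $x$ if it is defined over $E\langle x\rangle$, contains $x$, and satisfies
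$$M\cdot C\le 3n\operatorname{mult}_xC .$$
Short curves exist at every generic point. Indeed $\ell\varepsilon\le2n<3n$, and Seshadri constants do not change under extension of algebraically closed fields.

**Step 2. The fibration.** A *chain from* a generic point $x$ is a sequence
$$\{x\}=Z_0\subsetneq Z_1\subsetneq\dots\subsetneq Z_j$$
of irreducible closed subvarieties defined over $E\langle x\rangle$, built as follows. Take a generic point $z$ of $Z_i$ over $E\langle x\rangle$; it is a generic point of $X$, since it specializes to $x$. Take a curve $C$ short at $z$. Let $Z_{i+1}$ be the smallest closed subvariety defined over $E\langle x\rangle$ that contains $C$. All choices of $z$ are conjugate over $E\langle x\rangle$, so any of them can be used to produce a given $Z_{i+1}$.

Fix $x$ and a chain from $x$ that cannot be extended. Put $F=Z_j$ and $d=\dim F$, so that $1\le j\le d$. Maximality says:

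$(*)$ *$F$ contains every curve that is short at a generic point of $F$ over $E\langle x\rangle$.*

Let $y$ be a generic point of $F$ over $E\langle x\rangle$. We claim that every chain $(Z'_i)$ from $y$ lies in $F$.

Suppose $Z_i'\subset F$. Choose $z$ generic on $Z'_i$ over $E\langle x,y\rangle$. Let $C$ be a curve short at $z$ that produces $Z'_{i+1}$, and choose $z'$ generic on $C$ over $E\langle x,y,z\rangle$. The closure of $z$ over $E\langle x\rangle$ lies in $F$ and contains $y$, so it equals $F$. By $(*)$, we have $z'\in F$.

The pair $(z,z')$ has transcendence degree $\dim Z_i'+1$ both over $E\langle y\rangle$ and over $E\langle x,y\rangle$. It is therefore independent of the latter field over the former. Hence $z'$ is generic on $Z'_{i+1}$ over $E\langle x,y\rangle$. As $F$ is defined over this field, $Z'_{i+1}\subset F$. This proves the claim.

Choose $\sigma\in\mathrm{Aut}(\Omega/E)$ with $\sigma x=y$. Then $\sigma F$ ends a chain from $y$. So $\sigma F\subset F$, and hence $\sigma F=F$. Applying $\sigma^{-1}$ to the claim shows that every chain from $x$ lies in $F$. Thus $F$ is the unique largest variety occurring in a chain from $x$.

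In particular $F$ is invariant under $\mathrm{Aut}(\Omega/E(x))$. Its minimal field of definition over $E$ is therefore a subfield $K'$ of $E(x)=K$. Since $\sigma F=F$, the automorphism $\sigma$ fixes $K'$ pointwise. Since $y$ is generic on $F$ over $K'$, so is $x$. Thus $F$ descends to a geometrically integral $K'$-variety with function field $K$.

By conjugacy, the subfield $K'\subset K$ does not depend on $x$. An automorphism of the scheme $X$ preserves $E=H^0(X,\mathcal O_X)$. It extends to a semilinear automorphism of $X_\Omega$, which preserves generic points, short curves and chains. So it preserves $K'$.

Let $R_t$ be the $K'$-span of the $t$-fold products of elements of $H^0(X,M)$, inside the space of rational sections of $\omega_{X/E}^{-\ell t}$. By Step 1, $R$ is a polarization of $K/K'$. Automorphisms of $X$ act naturally on it.

**Step 3. The Hilbert function.** Put $\Lambda=E\langle x\rangle$. Trivializing $M$ at the generic point of $X$, we regard
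$$S=R_t\otimes_{K'}\Lambda\ \subset\ K\otimes_{K'}\Lambda$$
as a space of rational functions on $F_\Lambda$. Its elements are restrictions of sections in $H^0(X_\Lambda,tM)$.

Let $\mathcal O_i$ be the local ring of $F_\Lambda$ at the generic point of $Z_i$. Since $x\in Z_i$ lies over the generic point of the $K'$-variety $F$, this ring is regular and is a localization of $K\otimes_{K'}\Lambda$. Let $o_i$ be the order function of its maximal ideal $\mathfrak m_i$. For $0\ne s\in S$ we have $o_j(s)=0$. We need two more facts.

(a) *If $i<j$ and $o_i(s)>3nt$, then $s$ vanishes on $Z_{i+1}$.*

Let $z$ and $C\subset F$ produce $Z_{i+1}$. If $s$ did not vanish on $C$, we would have
$$tM\cdot C\ge o_i(s)\operatorname{mult}_zC>3nt\operatorname{mult}_zC,$$
contrary to shortness. So $s$ vanishes on $C$. Being defined over $\Lambda$, it vanishes on $Z_{i+1}$.

(b) *Each $\partial\in\mathrm{Der}_{K'}(\Lambda)$ acts on $S$, and $o_i(\partial s)\ge o_i(s)-1$. If $s\neq0$ and $o_i(s)>0$, then equality holds for some $\partial$.*

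The derivation $1\otimes\partial$ preserves $S$ and extends to $\mathcal O_i$, which gives the inequality. These derivations span the dual of the free module $\Omega^1_{\mathcal O_i/K}=\mathcal O_i\otimes_\Lambda\Omega^1_{\Lambda/K'}$. In characteristic $0$, the space $\mathfrak m_i/\mathfrak m_i^2$ injects into the fibre of this module. So the induced derivations of $\operatorname{gr}\mathcal O_i=\operatorname{Sym}(\mathfrak m_i/\mathfrak m_i^2)$ span all directional derivatives. One of them does not kill the leading form of $s$. This proves (b).

Now let $0\ne s\in S$ and $i<j$. By (b), applying $o_{i+1}(s)$ suitable derivations to $s$ gives $s'\in S$ with $o_{i+1}(s')=0$. By (a), $o_i(s')\le3nt$. By (b) again,
$$o_i(s)\le o_{i+1}(s)+3nt.$$
Hence $o_0(s)\le 3njt\le3ndt$. So $S$ injects into the space of jets of order $3ndt$ at the smooth point $x$ of $F_\Lambda$. That space has dimension $\binom{3ndt+d}{d}$. ∎

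*Proof of Theorem 2.1.* Induct on $n$, the case $n=0$ being trivial. By (F1) we may assume that $X\to Z$ is a $G$-Mori fibre space. Its generic fibre is a terminal Fano variety of dimension between $1$ and $n$ over $E=k(Z)$, and $G$ acts on it by scheme automorphisms. Proposition 2.2 gives the top step $K'\subset k(X)$.

The field $K'$ is the function field of a $k$-variety of smaller dimension. This variety is dominated by $X$, so it is geometrically rationally connected. Apply the induction hypothesis to it and to the image of $G$ in $\mathrm{Aut}(K'/k)$. ∎

## 3. Nilpotent groups

In this section all fields contain $\mathbb C$, and all groups are finite and act $\mathbb C$-linearly. A *place* of a field is a valuation ring containing $\mathbb C$ whose residue field is $\mathbb C$. The field $\mathbb C$ has the trivial place.

**Lemma 3.1.**

1. *Let $G$ act on a finite extension $K/E$ and fix a place of $E$. Then a subgroup of index at most $[K:E]$ fixes a place of $K$.*
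2. *Let $G\subset\mathrm{Bir}(X)$ fix a place of $\mathbb C(X)$. Then $G$ is abelian, has a fixed point on every projective equivariant model, and is generated by $\dim X$ elements.*

*Proof.* (1) The place has at most $[K:E]$ extensions. They are places, and $G$ permutes them.

(2) Let $v$ be the valuation. It is $G$-invariant, because an order-preserving automorphism of finite order of the value group is trivial. Let $U\subset\mathbb C(X)$ be an irreducible subrepresentation. The elements of $U$ of non-minimal value, together with $0$, form a $G$-stable hyperplane. So $\dim U=1$, and therefore $G$ is abelian.

The centre of $v$ on a projective equivariant model is a fixed point. On a smooth model, $G$ acts faithfully and diagonalizably on the tangent space at this point. ∎

We will use the following form of Bézout's theorem. Let $R$ polarize $K/E$, and let $f_0,\dots,f_d\in R_1$ be such that $f_1/f_0,\dots,f_d/f_0$ form a transcendence basis. Then
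$$[K:E(f_1/f_0,\dots,f_d/f_0)]\le\deg R,\tag{2}$$
with equality if the $f_i$ have no common zero on $\operatorname{Proj}R$.

**Proposition 3.2.** *Let $c\ge1$, and let $G$ be a nilpotent group whose Sylow $p$-subgroups are abelian for all $p>c$. Suppose that $G$ acts on a polarization $R$ of $K/E$ and fixes a place of $E$. Put $d=\operatorname{trdeg}(K/E)$ and $D=\deg R$. Then a subgroup of index at most $b(d,D)$ fixes a place of $K$, where*
$$b(0,D)=D,\qquad b(d,D)=D^2c^{2d-1}\quad(d\ge1).$$

*Proof.* Induct on $d$. The case $d=0$ is Lemma 3.1(1). For $d\ge1$ we first treat $E=\mathbb C$, by a second induction on the dimension of $V=R_1$. We then reduce the general case to this one.

**Case 1: $E=\mathbb C$ and $G$ is diagonalizable on $V$.** Choose eigenvectors $f_0,\dots,f_d$ such that the $x_i=f_i/f_0$ form a transcendence basis. The group $G$ rescales the $x_i$ by constants, so it fixes the lexicographic monomial place of $\mathbb C(x_1,\dots,x_d)$. By (2) and Lemma 3.1(1), a subgroup of index at most $D$ fixes a place of $K$.

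**Case 2: $E=\mathbb C$ and $G$ is not diagonalizable on $V$.** We choose a subgroup $G_1$ of index $p\le c$ and a $G_1$-stable subspace $V_1\subsetneq V$.

If $V$ is reducible, put $G_1=G$ and $p=1$. Let $V_1$ be an irreducible summand of dimension at least $2$.

If $V$ is irreducible, the image of $G$ in $\mathrm{PGL}(V)$ is a nontrivial nilpotent group. Choose $a\in G$ whose image is central of prime order $p$. On $V$ we have $gag^{-1}=\theta(g)a$ for a character $\theta\colon G\to\mu_p$, which is nontrivial by Schur's lemma. Put $G_1=\ker\theta$.

The element $a$ has $p$ eigenspaces. They are permuted transitively by $G$, and each is preserved by $G_1$. Let $V_1$ be one of them. Since $p$ divides $\dim V$ and $G$ is nilpotent, the Sylow $p$-subgroup of $G$ is nonabelian, so $p\le c$. If $\dim V_1=1$, then Case 1 applies to $G_1$ and gives total index at most $cD\le b(d,D)$.

So in both situations we may assume $\dim V_1\ge2$. Let $K_1$ be the field generated by the ratios of elements of $V_1$.

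* The space $V_1$ generates a polarization of $K_1/\mathbb C$, of dimension $d_1\ge1$ and some degree $D_1$.
* The spaces $K_1\cdot R_t\subset\operatorname{Frac}R$ form a polarization of $K/K_1$, of dimension $d_2=d-d_1<d$ and some degree $D_2$.

Take a resolution of $\operatorname{Proj}R$ on which the map given by $V_1$ is a morphism. Let $H$ and $H_1$ be the pullbacks of the hyperplane classes for $V$ and $V_1$. Both are nef and $H-H_1$ is effective, so
$$D=H^d\ge H_1^{d_1}H^{d_2}=D_1D_2 .$$

Apply the induction hypotheses first to $G_1$ acting on $K_1/\mathbb C$, and then to the resulting subgroup acting on $K/K_1$. We obtain a subgroup of $G$ that fixes a place of $K$ and has index at most
$$p\cdot b(d_1,D_1)\cdot b(d_2,D_2).$$
If $d_2\ge1$, this is at most $c\,(D_1D_2)^2c^{2d-2}\le b(d,D)$.

If $d_2=0$, then $p\le[K:K_1]=D_2$. This is clear for $p=1$; otherwise $a$ acts trivially on $K_1$ and with order $p$ on $K$. So the index is at most $D_2\cdot D_1^2c^{2d-1}\cdot D_2\le b(d,D)$.

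**Case 3: $E$ is arbitrary.** Let $O$ be the fixed place of $E$. Choose a finite-dimensional $G$-stable $\mathbb C$-subspace $U\subset R_1$ that spans $R_1$ over $E$, and put $\mathcal R=O[U]\subset R$.

Each $\mathcal R_t$ is a finitely generated torsion-free module over a valuation ring. So it is free, of rank $\dim_ER_t$. Hence the closed fibre of $\operatorname{Proj}\mathcal R$ is a complex projective scheme of dimension $d$. Let $Z$ be a $d$-dimensional irreducible component of it, with reduced structure.

Choose a valuation ring $W$ of $K$ dominating the local ring of $\operatorname{Proj}\mathcal R$ at the generic point of $Z$. Let $\kappa\supset\mathbb C(Z)$ be its residue field, and let $G_W$ be its stabilizer in $G$.

Choose $f_0,\dots,f_d\in U$ with no common zero on the closed fibre. On each translate $gZ$ they define a finite map to $\mathbb P^d$ of degree $\deg Z$. So the functions $x_i=f_i/f_0$ lie in every $gW$, and their residues are algebraically independent over $\mathbb C$. Therefore the $x_i$ are algebraically independent over $E$, and all the rings $gW$ restrict to the same valuation ring of $E(x_1,\dots,x_d)$, namely the Gauss extension of $O$.

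Each $gW$ has residue degree $[\kappa:\mathbb C(Z)]\deg Z$ over this ring. The fundamental inequality of valuation theory and (2) give
$$[G:G_W]\cdot[\kappa:\mathbb C(Z)]\cdot\deg Z\le D.\tag{3}$$

The group $G_W$ acts on the homogeneous coordinate ring of $Z$, compatibly with its action on $\kappa$. By Cases 1 and 2 and Lemma 3.1(1), a subgroup of $G_W$ of index at most $[\kappa:\mathbb C(Z)]\,b(d,\deg Z)$ fixes a place of $\kappa$. The preimage of this place in $W$ is a fixed place of $K$. By (3), the total index is at most $b(d,D)$. ∎

From now on fix $n\geq 1$ and put
$$Q=(2n)^n.$$

**Corollary 3.3.** *Let $X$ be a complex rationally connected $n$-fold and let $G\subset\mathrm{Bir}(X)$ be finite and nilpotent. Then a subgroup of index at most $Q^6$ fixes a place of $\mathbb C(X)$. This subgroup is abelian.*

*Proof.* By (F3) we may take $c=2n$. Apply Proposition 3.2 to the successive steps of the tower in Theorem 2.1. By (1), step $i$ costs an index of at most $(2n)^{4d_i}(2n)^{2d_i}$. The last assertion is Lemma 3.1(2). ∎

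**Remark 3.4.** For an arbitrary finite group, one can replace Case 2 by Jordan's theorem for $\mathrm{GL}(V)$, followed by Case 1. Case 3 then gives the index $D\cdot J(\mathrm{GL}_N(\mathbb C))$, where $N=\dim_E R_1$. Together with Theorem 2.1, this already proves the Jordan property of $\mathrm{Cr}_n(\mathbb C)$ with an explicit, much larger, constant. That proof uses neither boundedness of Fano varieties nor the classification of finite simple groups.

## 4. Weights of abelian normal subgroups

Take a tower as in Theorem 2.1, over any field $k$ of characteristic $0$. Let $A$ be an abelian normal subgroup of $G$, and let $A_i\subset A$ be the subgroup acting trivially on $K_i$. Then $B_i=A_{i-1}/A_i$ acts faithfully and $K_{i-1}$-linearly on $R^{(i)}_1$.

Write $\widehat B_i=\mathrm{Hom}(B_i,\bar k^\times)$ additively, and let $\Sigma_i\subset\widehat B_i$ be the set of weights of $R^{(i)}_1\otimes_k\bar k$. This set generates $\widehat B_i$. It is stable under $G$ and under $\mathrm{Gal}(\bar k/k)$.

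Since $X$ is geometrically integral, $R^{(i)}\otimes_k\bar k$ is a domain. So products of weight vectors are nonzero. Let $t\Sigma_i$ denote the set of sums of $t$ elements of $\Sigma_i$. Then (1) gives
$$|t\Sigma_i|\le(11nt)^{d_i}\qquad(t\ge1).\tag{4}$$

**Proposition 4.1.** *Let $k=\mathbb C$. Suppose that $A$ is a semisimple $G$-module and that $W=G/C_G(A)$ is abelian. Then $|W|\le Q^{16}$.*

*Proof.* By semisimplicity, $W$ embeds in the product of its images $W_i\subset\mathrm{Aut}(\widehat B_i)$. It suffices to prove $|W_i|\le(2n)^{16d_i}$. Put $w=\log_2|W_i|$; we may assume $w\ge1$.

The $W_i$-module $\widehat B_i$ is faithful and semisimple. So we can choose surjections $\pi_1,\dots,\pi_s$ from it onto simple modules such that the kernels $N_j\subset W_i$ of the actions on these modules satisfy
$$W_i\supsetneq N_1\supsetneq N_1\cap N_2\supsetneq\dots\supsetneq N_1\cap\dots\cap N_s=1 .$$
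Let $a_1,\dots,a_s$ be the successive indices. Then $\prod a_j=2^w$ and $s\le w$.

Since $W_i$ is abelian, every nonzero vector of the $j$-th simple module has stabilizer $N_j$. Also, the index $[H:H\cap N_j]$ does not decrease when a subgroup $H$ is enlarged. Hence every $\lambda\in\widehat B_i$ satisfies
$$|W_i\lambda|\ \ge\ \Bigl[W_i:\bigcap_{\pi_j(\lambda)\ne0}N_j\Bigr]\ \ge\prod_{\pi_j(\lambda)\ne0}a_j .$$

Choose $\sigma_j\in\Sigma_i$ with $\pi_j(\sigma_j)\ne0$. Let $\lambda=\sum\epsilon_j\sigma_j$, where the $\epsilon_j\in\{0,1\}$ are independent and uniformly random. For each $j$ we have $\pi_j(\lambda)\ne0$ with probability at least $1/2$. So the expectation of $\log_2|W_i\lambda|$ is at least $w/2$.

Each such orbit lies in $t\Sigma_i$ for some $t\le w$. By (4), $2^{w/2}\le(11nw)^{d_i}$. Putting $u=w/d_i$, we get
$$2^{u/2}/u\le11n^2.$$
The left side increases for $u\ge3$. At $u=16\log_2(2n)\le16n$ it is at least $16n^7$. Hence $u\le16\log_2(2n)$. ∎

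**Proposition 4.2.** *Under the hypotheses of Theorem B, every finite abelian subgroup $A\subset\mathrm{Bir}(X)$ has order at most $(2nm)^{30n}$.*

*Proof.* Take $G=A$. It suffices to prove $|B_i|\le(2nm)^{30d_i}$. Put $w=\log_2|B_i|$; we may assume $w\ge1$.

We use a standard consequence of Kneser's addition theorem. If a subset $Y\ni0$ generates a finite abelian group $C$, then
$$|tY|\ge\min\{|C|,\ (t+1)|Y|/2\}.$$

Let $\sigma\in\Sigma_i$ have order $e$. The integer $e$ has at most $w$ prime factors, so $e/\varphi(e)\le w+1\le2w$. The Galois orbit of $\sigma$ lies in $\Sigma_i\cap\langle\sigma\rangle$ and has at least $\varphi(e)/m\ge e/(2mw)$ elements. Apply the inequality above to this orbit together with $0$. It shows that every element of $\langle\sigma\rangle$ is a sum of at most $4mw$ elements of $\Sigma_i$.

The group $\widehat B_i$ is generated by at most $w$ elements of $\Sigma_i$. So each of its elements is a sum of at most $T=\lfloor4mw^2\rfloor$ elements of $\Sigma_i$. By (4),
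$$2^w\le(T+1)(11nT)^{d_i}\le(352\,nm^2w^4)^{d_i}.$$
Putting $u=w/d_i$, we get $2^u/u^4\le352\,n^5m^2$. The left side increases for $u\ge6$. At $u=30\log_2(2nm)\le30nm$ it exceeds $1000(nm)^{26}$. Hence $u\le30\log_2(2nm)$. ∎

## 5. Proofs of the main theorems

Let $\mathcal C_n$ be the class of finite groups that act faithfully on a complex rationally connected $n$-fold. It is closed under subgroups. It is also closed under quotients, since $G/N$ acts faithfully on the rationally connected variety $X/N$. This observation is applied to Frattini quotients in [Lo21], following Kuznetsova.

**Lemma 5.1.** *If $H\in\mathcal C_n$ is solvable, then $[H:\mathbf F(H)]\le Q^{91}$.*

*Proof.* Put $\bar H=H/\mathbf F(H)$ and $N=\mathbf F(\bar H)$. By Corollary 3.3 and (F4), $N$ has a characteristic abelian subgroup $W$ of index at most $Q^{12}$.

The subgroup $W$ is normal in $\bar H$. By (F5) and Clifford's theorem, it acts faithfully and semisimply on $A=\mathbf F(H)/\Phi(H)$. Apply Proposition 4.1 to the preimage of $W$ in $H/\Phi(H)$. This gives $|W|\le Q^{16}$, so $|N|\le Q^{28}$. Finally, (F5) applied to $\bar H$ gives $|\bar H|\le|N|^{13/4}\le Q^{91}$. ∎

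**Lemma 5.2.** *If $H\in\mathcal C_n$ has no nontrivial solvable normal subgroup, then $|H|\le Q^{703}$.*

*Proof.* The socle of $H$ is a product $S_1\times\dots\times S_r$ of nonabelian simple groups, and $H$ acts faithfully on it. So
$$|H|\le r!\prod|\mathrm{Aut}\,S_j|.$$
Each $S_j$ has a noncyclic Sylow $2$-subgroup, hence a subquotient $(\mathbb Z/2)^2$. By (F3), $r\le n$. We divide the factors into four classes, putting each in the first class that applies.

*Alternating groups.* The group $\mathfrak A_l$ contains $(\mathbb Z/2)^{2\lfloor l/4\rfloor}$, and $l\le7\lfloor l/4\rfloor$ for $l\ge5$. By (F3), the degrees of these factors sum to at most $7n$. So the product of their orders is at most $(7n)^{7n}\le Q^{21}$.

*The groups $\mathrm{PSL}_2(\mathbb F_q)$.* A Borel subgroup has the form $\mathbb F_q\rtimes\mathbb Z/h$, where $h=(q-1)/\gcd(2,q-1)\ge2$. The action of $\mathbb Z/h$ is faithful and semisimple. Proposition 4.1, applied to the product of these Borel subgroups, gives $\prod h\le Q^{16}$. Since $|\mathrm{PSL}_2(\mathbb F_q)|\le h^6$, the product of the orders of these factors is at most $Q^{96}$.

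*Other groups of Lie type, excluding the Tits group.* Let $S$ be such a factor. Its absolute root system has rank $l\ge2$ and $\nu\ge3l/2$ positive roots. Let $U$ be a Sylow subgroup of $S$ in the defining characteristic. The order formulas give
$$|U|=q^\nu,\qquad |S|\le q^{2\nu+l},$$
where $q$ is the usual parameter (the square root of the field size for the Suzuki and Ree groups). Hence $|U|\ge|S|^{3/8}$. By (F6), every abelian subgroup of $U$ has index at least $|S|^{3/8-1/3}=|S|^{1/24}$ in $U$.

The product of these groups $U$ is nilpotent. Each of its abelian subgroups lies in the product of its projections, and so has index at least $\prod|S|^{1/24}$. By Corollary 3.3, the product of the orders of these factors is at most $Q^{144}$.

*Sporadic groups and the Tits group.* Each has fewer than $2^{180}$ automorphisms. Together they contribute at most $2^{180n}\le Q^{180}$ to $\prod|\mathrm{Aut}\,S_j|$.

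Using $r!\le Q$, and $|\mathrm{Aut}\,S|\le|S|^2$ for the first three classes, we obtain
$$|H|\le Q^{1+2(21+96+144)+180}=Q^{703}.\qquad∎$$

*Proof of Theorem A.* Let $H$ be the largest solvable normal subgroup of $G$. Apply Lemma 5.2 to $G/H$ and Lemma 5.1 to $H$. They show that the nilpotent group $\mathbf F(H)$ has index at most $Q^{794}$ in $G$.

By Corollary 3.3, a subgroup of index at most $Q^{800}$ in $G$ fixes a place of $\mathbb C(X)$. Lemma 3.1(2) gives part (1), and (F4) then gives part (2). ∎

*Proof of Theorem B.* The variety $X$ and the action of $G$ are defined over a finitely generated subfield of $k$, which embeds in $\mathbb C$. So $G\in\mathcal C_n$. By Theorem A, $G$ has an abelian subgroup of index at most $(2n)^{800n}$. By Proposition 4.2, this subgroup has order at most $(2nm)^{30n}$. ∎

## 6. Two consequences

**Corollary 6.1.** *Let $X$ be a complex klt Fano variety of dimension $n\ge 1$. The fundamental group of its smooth locus has a normal abelian subgroup of index at most $(2n)^{1600n}$.*

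*Proof.* This group is finite [Br]. It acts faithfully on the corresponding quasi-étale cover of $X$. That cover is a klt Fano variety, hence rationally connected [Zh]. Apply Theorem A. ∎

The next statement makes effective the lower bounds on essential dimension that Reichstein [Re] deduced from the Jordan property.

**Corollary 6.2.** *Let $G$ be a nontrivial finite group. If $e=\mathrm{ed}_{\mathbb C}(G)$, then $J(G)\le(2e)^{1600e}$. If $e=\mathrm{ed}_{\mathbb Q}(G)$, then $|G|\le(2e)^{830e}$. In particular, there is an absolute constant $c>0$ such that for all primes $p\ge5$,*
$$\mathrm{ed}_{\mathbb C}(\mathrm{PSL}_2(\mathbb F_p))\ge\frac{c\log p}{\log\log p},\qquad \mathrm{ed}_{\mathbb Q}(\mathbb Z/p)\ge\frac{c\log p}{\log\log p}.$$

*Proof.* By definition, $G$ acts faithfully on a $k$-variety of dimension $\mathrm{ed}_k(G)$ that is dominated by a linear representation. This variety is geometrically rationally connected. Apply Theorems A and B. ∎
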